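\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{cont}[subsection]{Contents}
\begin{document}
\title[Quadric fibrations of bounded degree]{On the rationality of quadric fibrations of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine asymptotically where very general quadric fibrations of fixed degree over $\mathbb P^n$ become rational. For $d\geq4$ and $n\geq15$ a very general complex hypersurface of bidegree $(d,2)$ in $\mathbb P^n\times\mathbb P^m$ is not retract rational for $1\leq m<\sum_{j\leq d}\binom nj$, and it is rational for $m\geq\binom{n+d}d$. The same holds for $d=3$ when $2^m>n$. For fixed $m\geq2$ and large $n$ we decide the rationality problem for very general split quadric fibrations of all but $m+2$ types. As an application we show that rationality is not a deformation invariant of Fano manifolds of any given index.
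\end{abstract}
\subjclass[2020]{14E08, 14M20, 14C15, 11E04}
\maketitle

\section{Introduction}

Let $n\geq2$ and $m\geq1$, and let $0\leq d_0\leq d_1\leq\cdots\leq d_m$ be integers of the same parity with $d_m>0$. Let $\mathbf P$ be the $\mathbb P^m$-bundle over $\mathbb P^n$ with homogeneous coordinates $x_0,\ldots,x_n,y_0,\ldots,y_m$, on which $(\lambda,\mu)\in\mathbb G_m^2$ acts by $x_i\mapsto\lambda x_i$ and $y_i\mapsto\mu\lambda^{(d_0-d_i)/2}y_i$. A \emph{quadric fibration of type} $(d_0,\ldots,d_m)$ is a hypersurface $X\subset\mathbf P$ with an equation
\begin{equation}\label{eq:X}
\sum_{0\leq i\leq j\leq m}a_{ij}(x_0,\ldots,x_n)\,y_iy_j=0,
\end{equation}
where $a_{ij}$ is a form of degree $(d_i+d_j)/2$. We do not require $X$ to be flat over $\mathbb P^n$. The fibrations of type $(d,\ldots,d)$ are the hypersurfaces of bidegree $(d,2)$ in $\mathbb P^n\times\mathbb P^m$. The ground field is $\mathbb C$ unless another one is named. A general $X$ is smooth and irreducible by Bertini's theorems. We call $X$ \emph{very general} if the coefficients of the $a_{ij}$ are algebraically independent over $\mathbb Q$.

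For every integer $D\geq0$ put
$$N(D)=\#\{i\mid d_i\leq D\},\qquad W(n,D)=\sum_{j=0}^D\binom nj.$$
When $m\geq2$ and $N(D)>\binom{n+D}D$ for some $D$, a count of constants gives a rational section, so $X$ is rational (Proposition \ref{prop:rat}). Our first result is a converse, in which the number $\binom{n+D}D$ of all monomials of degree at most $D$ in $n$ variables is replaced by the number $W(n,D)$ of square-free ones.

\begin{thm}\label{thm:large}
Assume that $d_0\geq3$, that $2^m>n$, and that $N(D)\leq W(n,D)$ for every $D$. Then a very general quadric fibration of type $(d_0,\ldots,d_m)$ over $\mathbb P^n$ has no integral decomposition of the diagonal.
\end{thm}

A smooth projective variety without such a decomposition is not retract rational, and hence it is not stably rational (see \cite{CTP}). Our second result deals with small $m$. Here a single entry of degree at least four is enough.

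\begin{thm}\label{thm:small}
Assume that $n\geq\max(15,3m-3)$, that $d_1>0$ and $d_m\geq4$, and that the type is not $(0,2,\ldots,2,4)$, which for $m=1$ means $(0,4)$. Then a very general quadric fibration of type $(d_0,\ldots,d_m)$ over $\mathbb P^n$ has no integral decomposition of the diagonal.
\end{thm}

For fibrations of a fixed degree these results give the following

\begin{cor}\label{cor:degree}
Let $d\geq3$ and let $X\subset\mathbb P^n\times\mathbb P^m$ be a very general hypersurface of bidegree $(d,2)$.
\begin{enumerate}
\item[$(a)$] If $\log_2n<m<W(n,d)$, then $X$ is not retract rational.
\item[$(b)$] If $d\geq4$, $n\geq15$ and $1\leq m<W(n,d)$, then $X$ is not retract rational.
\item[$(c)$] If $m\geq\binom{n+d}d$, then $X$ is rational.
\end{enumerate}
Moreover $W(n,d)\geq\big(1-\frac{d^2}{n+1}\big)\binom{n+d}d$.
\end{cor}

So for every fixed $d\geq3$ the passage from stable irrationality to rationality takes place at $m=(1+O(1/n))\,n^d/d!$. For fibrations of a fixed rank we get

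\begin{cor}\label{cor:rank}
Let $m\geq2$ and $n\geq\max(15,2^m)$. Exclude the $m+1$ types with $d_m=3$ and the type $(0,2,\ldots,2,4)$. A very general quadric fibration of any other type is rational if $d_1=0$ or $d_m\leq2$, and otherwise it is not retract rational.
\end{cor}

For conic fibrations this leaves only the types $(1,1,3)$, $(1,3,3)$, $(3,3,3)$ and $(0,2,4)$. The first of these is the blow-up of a cubic hypersurface along a line. We do not decide the excluded types, nor the range $W(n,d)\leq m<\binom{n+d}d$ in Corollary \ref{cor:degree}, nor the hypersurfaces of bidegree $(2,2)$. Finally we have

\begin{cor}\label{cor:fano}
For every $i\geq1$ the smooth hypersurfaces of bidegree $(3,2)$ in $\mathbb P^{i+2}\times\mathbb P^{3i+1}$ are Fano manifolds of index $i$. Some of them are rational, while the very general one is not retract rational.
\end{cor}

The use of unramified cohomology for quadric fibrations goes back to Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. It was combined with the specialization method of \cite{Vo} and \cite{CTP} by Hassett, Pirutka and Tschinkel \cite{HPT}, who treated bidegree $(2,2)$ in $\mathbb P^2\times\mathbb P^3$ and proved that rationality is not a deformation invariant. The problem for arbitrary types was studied by Schreieder, who obtained stable irrationality when the $d_i$ are large in terms of $n$ in \cite{S1}, and settled all but two types with $(n,m)=(2,3)$ in \cite{S2}. Further cases can be found in \cite{AO}, \cite{ABP}, \cite{NO}, \cite{LZ} and \cite{FL}. The first bounds for hypersurfaces in which the degree does not grow with the dimension are due to Hotchkiss \cite{Ho} and to B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ}. Liang and Xu \cite{LX} extended these to products of projective spaces, and the case $m=n$ of Corollary \ref{cor:degree}$(a)$ is theirs. Their theorems for factors of unequal dimension reach bidegree $(d,2)$ only for $m=1$.

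Several of our tools are taken from these works. Perturbing a subform of a Pfister form, so that a symbol stays non-zero but dies along the boundary, is the method of Schreieder \cite{S3}. Specializing zero-cycles in affine families is due to Lange and Schreieder \cite{LS}. Lowering the degree by a change of coordinates is the key idea of \cite{Ho}. Rescaling the normal directions of a subvariety with different weights, and using products of two $2\times2$ minors in degree four, are devices of \cite{BBPZ}. What we add is one reference equation, built from the Laurent polynomial $\xi_1+\cdots+\xi_e+(\xi_1\cdots\xi_e)^{-1}$, together with three economical ways to reach it. The first of them uses up only the constant and the linear square classes. Every other square-free monomial remains available as a coefficient, and this is why Theorem \ref{thm:large} is asymptotically sharp.

\begin{cont}
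The next section contains the rationality constructions. In the third section we introduce an affine quadric fibration and use a symbol in Galois cohomology to find a non-trivial zero-cycle on it. In the fourth section we give a criterion, in terms of finitely many polynomial congruences, for an open subset of $X$ to degenerate to this variety. We verify the criterion in the last two sections, which contain the proofs of the results above.
\end{cont}

\section{Rational fibrations}

\begin{prop}\label{prop:rat}
Let $m\geq2$. A general quadric fibration $X$ of type $(d_0,\ldots,d_m)$ is rational in each of the following cases:
\begin{enumerate}
\item[$(a)$] $N(D)>\binom{n+D}D$ for some $D\geq0$;
\item[$(b)$] $d_m\leq2$ and $n\geq2^m$.
\end{enumerate}
\end{prop}
\begin{proof}
$(a)$ The generic fibre of $X\to\mathbb P^n$ is a smooth quadric of positive dimension, so it is enough to find a rational point on it. Set $x_0=1$, set $y_i=0$ when $d_i>D$, and let the other $N(D)$ coordinates $y_i$ be complex constants. The left side of \eqref{eq:X} becomes a polynomial of degree at most $D$ in $x_1,\ldots,x_n$. Its $\binom{n+D}D$ coefficients are quadratic forms in these constants. There are more unknowns than forms, so the forms have a non-trivial common zero.

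$(b)$ Set $x_0=y_m=1$ and regard \eqref{eq:X} as an equation in $x_1,\ldots,x_n$ over the field $\mathbb C(y_0,\ldots,y_{m-1})$. If $d_m=1$ it is linear. If $d_m=2$ its homogenization is a quadratic form in $n+1>2^m$ variables. This form is non-degenerate, since it specializes to $a_{mm}$, and it is isotropic by the Tsen--Lang theorem \cite{La}. In both cases $X$ is rational.
\end{proof}

\section{A non-trivial zero-cycle}

Let $e\geq2$ and let $\xi_1,\ldots,\xi_e$ be the coordinates of $\mathbb G_m^e$. By a \emph{monomial} we mean in this section a Laurent monomial in the $\xi_i$ with coefficient $1$. Its \emph{class} is the set of those $i$ for which the exponent of $\xi_i$ is odd. Put
$$h=\xi_1+\cdots+\xi_e+(\xi_1\cdots\xi_e)^{-1}.$$
Since $e\geq2$, the $e+1$ terms of $h$ have distinct classes. Let $\kappa=\bigcup_r\mathbb C((\epsilon^{1/r}))$ be the algebraically closed field of Puiseux series, and let $t=\epsilon^{-1}$.

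\begin{defn}\label{def:datum}
A \emph{datum} is a sequence of monomials $c_0,c_1,\ldots,c_s$ with pairwise distinct classes, together with an index $k\in\{1,\ldots,e\}$ such that $c_0\xi_k$ has the same class as one of $c_1,\ldots,c_s$. Its \emph{reference variety} is the hypersurface $V\subset\mathbb G_m^e\times\mathbb A^s$ over $\kappa$ given by
\begin{equation}\label{eq:V}
c_0h^2+c_1z_1^2+\cdots+c_sz_s^2=t\,c_0\xi_k.
\end{equation}
\end{defn}

For a field $E$ of characteristic zero and $\xi_1,\ldots,\xi_e\in E^*$ we write $\alpha$ for the symbol $(\xi_1,\ldots,\xi_e)\in H^e(E,\mathbb Z/2)$. In the next two lemmas $E$ is a field containing $\kappa$ which is complete for a discrete valuation $\nu$ that is trivial on $\kappa$, and $\xi_1,\ldots,\xi_e\in E^*$ are elements with $\alpha\neq0$.

\begin{lemma}\label{lem:min}
If $b_1,\ldots,b_r$ are monomials with distinct classes and $f_1,\ldots,f_r\in E$, then
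$$\nu\Big(\sum_ib_if_i^2\Big)=\min_i\nu(b_if_i^2).$$
\end{lemma}
\begin{proof}
Let $\sigma$ be the sum. Suppose that the minimum is attained at $i=1$ and that $\nu(\sigma)>\nu(b_1f_1^2)$. Then $f_1\neq0$, and by Hensel's lemma $1-\sigma/(b_1f_1^2)=u^2$ for a unit $u$. So $(uf_1,f_2,\ldots,f_r)$ is a non-trivial zero of the form $\langle b_1,\ldots,b_r\rangle$. The classes are distinct and $-1$ is a square, so this is a subform of the Pfister form $\bigotimes_i\langle1,-\xi_i\rangle$. The symbol of an isotropic Pfister form vanishes (see \cite{EL}), which contradicts $\alpha\neq0$.
\end{proof}

\begin{lemma}\label{lem:bounded}
If $z_1,\ldots,z_s\in E$ satisfy \eqref{eq:V}, then $\nu(\xi_i)=0$ for all $i$ and $\nu(z_j)\geq0$ for all $j$.
\end{lemma}
\begin{proof}
Applying Lemma \ref{lem:min} to the left side of \eqref{eq:V} we get
\begin{equation}\label{eq:min}
\nu(c_0\xi_k)=\min\big(\nu(c_0h^2),\nu(c_1z_1^2),\ldots,\nu(c_sz_s^2)\big).
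\end{equation}
In particular $\nu(\xi_k)\leq2\nu(h)$. Applying it to the terms of $h$ we get
$$\nu(h)=\min\Big(\nu(\xi_1),\ldots,\nu(\xi_e),-\sum_i\nu(\xi_i)\Big).$$
Therefore $\nu(h)\leq\nu(\xi_k)\leq2\nu(h)$, and so $\nu(h)\geq0$. The $e+1$ numbers in the last minimum are thus non-negative and have sum zero, so they all vanish. Now \eqref{eq:min} gives $\nu(z_j)\geq0$.
\end{proof}

The following is a version of Merkurjev's pairing \cite{Me}. It needs no hypothesis on the singularities of $V$.

\begin{lemma}\label{lem:pairing}
For every field $L\supseteq\kappa$ the rule
$$\mathrm{ev}(Q)=\mathrm{Cor}_{L(Q)/L}\big(\xi_1(Q),\ldots,\xi_e(Q)\big)$$
on closed points $Q\in V_L$ induces a homomorphism $CH_0(V_L)\to H^e(L,\mathbb Z/2)$.
\end{lemma}
\begin{proof}
Let $C\subset V_L$ be a closed integral curve and let $\phi\in L(C)^*$. We have to show that $\mathrm{ev}(\mathrm{div}\,\phi)=0$. Let $\nu$ run through the places of $L(C)/L$, with residue fields $L(\nu)$ and residue maps $\partial_\nu$. The reciprocity law for proper curves (Proposition 2.2 of \cite{Ro}) says that
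$$\sum_\nu\mathrm{Cor}_{L(\nu)/L}\,\partial_\nu\big((\phi)\cup\alpha\big)=0.$$
Suppose that $\nu$ has a centre $Q$ on $C$. Then the $\xi_i$ are units at $\nu$, so the term at $\nu$ is $\nu(\phi)[L(\nu):L(Q)]\,\mathrm{ev}(Q)$. These terms add up to $\mathrm{ev}(\mathrm{div}\,\phi)$ by Example 1.2.3 of \cite{Fu}. Suppose that $\nu$ has no centre on $C$. Since $C$ is closed in $\mathbb G_m^e\times\mathbb A^s$, either $\nu(\xi_i)\neq0$ for some $i$ or $\nu(z_j)<0$ for some $j$. By Lemma \ref{lem:bounded} the class $\alpha$ vanishes over the completion of $L(C)$ at $\nu$, and hence the term at $\nu$ is zero.
\end{proof}

\begin{prop}\label{prop:point}
There are a field $L\supseteq\kappa$ and a smooth point $P\in V(L)$ whose class in $CH_0(V_L)$ is non-zero.
\end{prop}
\begin{proof}
Let $L_0=\mathbb C(\xi_1,\ldots,\xi_e)$ be the rational function field and let $L=\bigcup_rL_0((\epsilon^{1/r}))$. By Definition \ref{def:datum} we have $c_0\xi_k=c_jb^2$ for some $j\geq1$ and some monomial $b$. The element $1-\epsilon h^2/\xi_k$ is a non-zero square in $L_0((\epsilon))$. Let $P$ be the point whose first $e$ coordinates are the $\xi_i$, with
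$$z_j=\epsilon^{-1/2}\,b\,(1-\epsilon h^2/\xi_k)^{1/2}$$
and with all other $z_i$ equal to zero. It satisfies \eqref{eq:V}, and it is a smooth point because $z_j\neq0$. The symbol $\alpha$ is non-zero over $L_0$, as one sees by taking residues along $\xi_1,\ldots,\xi_e$ in turn. Galois cohomology with coefficients in $\mathbb Z/2$ injects from $L_0$ into each $L_0((\epsilon^{1/r}))$, and hence into $L$. So $\mathrm{ev}(P)\neq0$, and Lemma \ref{lem:pairing} applies.
\end{proof}

\section{Construction of the degeneration}

Fix a type and an index $l$. The chart $x_0=y_l=1$ of $\mathbf P$ is an affine space of dimension $n+m$. We call a polynomial on it \emph{admissible} if it is the restriction of an expression \eqref{eq:X}. In other words it has the form $\sum_{i\leq j}a_{ij}y_iy_j$, where $y_l=1$ and $a_{ij}$ is a polynomial in $x_1,\ldots,x_n$ of degree at most $(d_i+d_j)/2$.

Suppose that the $n+m$ coordinates of the chart are divided into three groups, the last of which may be empty:
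$$\xi_1,\ldots,\xi_e;\qquad u_1,\ldots,u_g;\qquad z_{g+1},\ldots,z_s.$$
Suppose also that to each $u_j$ we have attached a monomial $p_j$ in the $\xi_i$, which we call its \emph{target}. In the ring $\mathbb Q[\xi^{\pm1},u,z]$ consider the ideals
$$I_0=0,\qquad I_j=(u_1-p_1,\ldots,u_j-p_j)\quad(1\leq j\leq g).$$

\begin{prop}\label{prop:criterion}
Assume that there are a datum $c_0,\ldots,c_s,k$ and admissible polynomials $\Phi_1,\ldots,\Phi_g,\Psi,\Psi'$ with rational coefficients such that
\begin{enumerate}
\item[$(a)$] $\Phi_j-c_j(u_j-p_j)^2\in I_{j-1}+(u_j-p_j)^2I_g$ for $1\leq j\leq g$,
\item[$(b)$] $\Psi\equiv c_0h^2+\sum_{j>g}c_jz_j^2$ and $\Psi'\equiv c_0\xi_k$ modulo $I_g$.
\end{enumerate}
Then a very general quadric fibration of the given type has no integral decomposition of the diagonal.
\end{prop}
\begin{proof}
Let $G$ be the equation of a very general fibration $X$ on the chart. Let $K=\kappa((\tau))$, put $r_j=3^{g-j}$, and consider the admissible polynomial
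$$F=\sum_{j=1}^g\tau^{-2r_j}\Phi_j+\Psi-t\Psi'+\tau G$$
over $K$. Let $Y\subset\mathbf P_K$ be the fibration which it defines. The coefficients of $G$ are algebraically independent over $\mathbb Q(t,\tau)$, and hence so are those of $F$. Therefore $X$ and $Y$ are both obtained by field extension from the generic fibration of this type over $\mathbb Q$. In particular $Y$ is smooth and geometrically irreducible. The existence of a decomposition of the diagonal is not affected by extensions of algebraically closed fields, as one sees by spreading out and specializing the cycles involved. So it is enough to prove that $Y_{\overline K}$ has no such decomposition.

Let $Y^\circ\subset Y$ be the part of the chart where $\xi_1\cdots\xi_e\neq0$. There we may replace $u_1,\ldots,u_g$ by new coordinates $z_1,\ldots,z_g$, defined by
$$u_j=p_j+\tau^{r_j}z_j.$$
After this substitution the elements of $I_g$ are divisible by $\tau$. For $j\geq2$ the elements of $I_{j-1}$ are divisible by $\tau^{r_{j-1}}$, and $r_{j-1}\geq2r_j+1$. So by $(a)$
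$$\tau^{-2r_j}\Phi_j\in c_jz_j^2+\tau\,\mathbb Q[\tau][\xi^{\pm1},z].$$
Together with $(b)$ this shows that in the new coordinates $F$ has coefficients in $\kappa[[\tau]]$, and that
$$F\equiv c_0h^2+\sum_{j=1}^sc_jz_j^2-t\,c_0\xi_k\pmod\tau.$$
Thus $F$ defines a flat $\kappa[[\tau]]$-scheme $\mathcal V\subset\mathbb G_m^e\times\mathbb A^s$ whose generic fibre is $Y^\circ$ and whose special fibre is the reference variety $V$.

Suppose now that $Y_{\overline K}$ has a decomposition of the diagonal. It is defined over a finite extension of $K$, that is, over $K'=\kappa((\tau^{1/q}))$ for some $q$. As $Y^\circ$ is affine and $Y$ is projective of positive dimension, we may enlarge $q$ so that $Y\setminus Y^\circ$ has a $K'$-point. For every field $L'\supseteq K'$ the degree map $CH_0(Y_{L'})\to\mathbb Z$ is an isomorphism (Lemma 1.3 of \cite{ACP}). So this point generates $CH_0(Y_{L'})$, and the localization sequence gives $CH_0(Y^\circ_{L'})=0$.

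Take $L$ and $P$ as in Proposition \ref{prop:point}. Let $R=L[[\tau^{1/q}]]$ and let $L'$ be its field of fractions. By Hensel's lemma the smooth point $P$ lifts to a section of $\mathcal V_R$. The specialization homomorphism
$$CH_0(Y^\circ_{L'})\longrightarrow CH_0(V_L)$$
of \S20.3 of \cite{Fu}, which does not require properness, maps the generic point of this section to $P$. Its source is zero, so the class of $P$ is zero. This contradicts Proposition \ref{prop:point}.
\end{proof}

\section{Fibrations of large rank}

\begin{proof}[Proof of Theorem \ref{thm:large}]
We work in the chart $x_0=y_0=1$. Since $d_0\geq3$, every polynomial of degree at most three in the $x_i$ and at most two in the $y_i$ is admissible. We will verify the conditions of Proposition \ref{prop:criterion} in two cases.

\emph{First case: $m\geq n$.} Let $e=g=n$ and $s=m$. Put $\xi_i=x_i$ and $u_j=y_j$ for $1\leq i,j\leq n$, and put $z_j=y_j$ for $j>n$. The target of $y_j$ is $p_j=(x_1\cdots x_j)^{-1}$. Let
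$$\Phi_j=x_{j-1}(x_jy_j-y_{j-1})^2\qquad(1\leq j\leq n).$$
Modulo $I_{j-1}$ we have $y_{j-1}\equiv x_jp_j$. So condition $(a)$ holds with $c_j=x_{j-1}x_j^2$. The classes of $c_1,\ldots,c_n$ are $\emptyset,\{1\},\ldots,\{n-1\}$.

List the square-free monomials in $x_1,\ldots,x_n$ by non-decreasing degree as $b_0,b_1,\ldots$, so that $b_0,\ldots,b_n$ are those of degree at most one. For every $j\leq m$ we have
$$j+1\leq N(d_j)\leq W(n,d_j).$$
Hence $b_j$ exists and has degree at most $d_j$. Put $c_j=b_j$ for $n<j\leq m$. Then the polynomials
$$\Psi=x_n(x_1+\cdots+x_n+y_n)^2+\sum_{j=n+1}^mc_jy_j^2,\qquad\Psi'=x_n^2$$
are admissible, and they satisfy $(b)$ with $c_0=x_n$ and $k=n$. The class of $c_0$ is $\{n\}$, and the classes of $c_{n+1},\ldots,c_m$ are distinct and have at least two elements. Finally $c_0\xi_k$ has the same class as $c_1$. So we have a datum.

\emph{Second case: $m<n<2^m$.} Then $m\geq2$. Let $e=m$ and $g=s=n$, and put $\xi_i=y_i$ and $u_j=x_j$. List the subsets of $\{1,\ldots,m\}$ as follows. Begin with $S_0=\emptyset$ and $S_j=\{1,\ldots,j\}$ for $1\leq j\leq m$, and continue with all other subsets by non-decreasing cardinality. Since $n<2^m$ we get distinct sets $S_0,\ldots,S_n$. For each $j\geq1$ there are indices $a(j)<j$ and $b(j)$ such that $S_j$ is the disjoint union of $S_{a(j)}$ and $\{b(j)\}$. The target of $x_j$ is $p_j=\prod_{i\in S_j}y_i^{-1}$, and we put $p_0=1$. Let
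\begin{gather*}
\Phi_j=x_{j-1}(y_{b(j)}x_j-x_{a(j)})^2\qquad(1\leq j\leq n),\\
\Psi=x_n(y_1+\cdots+y_m+x_m)^2,\qquad\Psi'=x_ny_{b(n)}.
\end{gather*}
These polynomials are admissible. Modulo $I_{j-1}$ we have $x_{j-1}\equiv p_{j-1}$ and $x_{a(j)}\equiv y_{b(j)}p_j$. So $(a)$ holds with $c_j=p_{j-1}y_{b(j)}^2$, whose class is $S_{j-1}$. Since $p_m=(y_1\cdots y_m)^{-1}$, condition $(b)$ holds with $c_0=p_n$ and $k=b(n)$. The class of $c_0$ is $S_n$, and $c_0\xi_k=p_{a(n)}$ has the same class as $c_{a(n)+1}$. So we have a datum in this case, too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fano}]
Put $n=i+2$ and $m=3i+1$, and let $X$ be a smooth hypersurface of bidegree $(3,2)$. Its anticanonical bundle is $\mathcal O_X(i,3i)$. By the Lefschetz theorem its Picard group is freely generated by $\mathcal O_X(1,0)$ and $\mathcal O_X(0,1)$, so $X$ is Fano of index $i$. We have $m\geq n+1$ and
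$$W(n,3)\geq1+n+\binom n2\geq4i+3>m.$$
By Theorem \ref{thm:large} a very general $X$ is not retract rational.

Now consider the linear system defined by $a_{00}=0$. Its base locus is the section $y_1=\cdots=y_m=0$. A member is smooth along this section if $a_{01},\ldots,a_{0m}$ have no common zero in $\mathbb P^n$, and this holds for a general member because $m\geq n+1$. By Bertini's theorem a general member is therefore smooth. Its generic fibre over $\mathbb P^n$ is an irreducible quadric with a smooth rational point, so this member is rational.
\end{proof}

\section{Fibrations of small rank}

In this section $e=\lfloor n/3\rfloor\geq5$, and we work in the chart $x_0=y_m=1$. Rename the coordinates $x_1,\ldots,x_n$ as
$$\xi_1,\ldots,\xi_e;\qquad v_1,\ldots,v_e;\qquad w_1,\ldots,w_e;\qquad\zeta_i\quad(1\leq i\leq n-3e).$$
There are at most two $\zeta_i$. The indices of $\xi$ and $v$ are read modulo $e$, and we put $w_0=1$. The variables $u_1,\ldots,u_{2e}$ of the fourth section will be $v_1,\ldots,v_e,w_1,\ldots,w_e$, in this order. The target of $v_j$ is $\xi_j\xi_{j+1}$ and the target of $w_j$ is $(\xi_1\cdots\xi_j)^{-1}$. Consider the following polynomials:
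\begin{align*}
A_1&=(v_1-\xi_1\xi_2)^2,\\
A_j&=(\xi_{j-1}v_j-v_{j-1}\xi_{j+1})(v_j-\xi_j\xi_{j+1})&&(2\leq j\leq e),\\
A_{e+j}&=(v_{j-1}w_j-\xi_{j-1}w_{j-1})(v_jw_j-\xi_{j+1}w_{j-1})&&(1\leq j\leq e),\\
B&=\xi_e(\xi_1+\cdots+\xi_e+w_e)^2+\sum_iv_i\zeta_i^2,\\
B'&=\xi_e^2.
\end{align*}
They involve only $x_1,\ldots,x_n$, and they have degree at most four.

\begin{lemma}\label{lem:quartic}
The following holds:
\begin{enumerate}
\item[$(a)$] for $1\leq j\leq2e$ we have $A_j\equiv\gamma_j(u_j-p_j)^2$ modulo $I_{j-1}$, where
$$\gamma_1=1,\quad\gamma_j=\xi_{j-1}\ \ (2\leq j\leq e),\quad\gamma_{e+j}=\xi_{j-1}\xi_j^2\xi_{j+1}\ \ (1\leq j\leq e);$$
\item[$(b)$] we have $B\equiv\xi_eh^2+\sum_i\xi_i\xi_{i+1}\zeta_i^2$ modulo $I_{2e}$;
\item[$(c)$] the monomials $\gamma_1,\ldots,\gamma_{2e}$, the monomial $\xi_e$, and the targets of $v_1,\ldots,v_e$ and of $w_3,\ldots,w_e$ have pairwise distinct classes. Except for the targets of the $w_j$, these classes have at most two elements.
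\end{enumerate}
\end{lemma}
\begin{proof}
For $2\leq j\leq e$ we have $v_{j-1}\equiv\xi_{j-1}\xi_j$ modulo $I_{j-1}$, so the first factor of $A_j$ is congruent to $\xi_{j-1}$ times the second. Modulo $I_{e+j-1}$ we have $v_{j-1}\equiv\xi_{j-1}\xi_j$, $v_j\equiv\xi_j\xi_{j+1}$ and $w_{j-1}\equiv\xi_jp_{e+j}$. So the two factors of $A_{e+j}$ are congruent to
$$\xi_{j-1}\xi_j(w_j-p_{e+j})\quad\text{and}\quad\xi_j\xi_{j+1}(w_j-p_{e+j}).$$
This proves $(a)$, and $(b)$ is immediate. The classes in $(c)$ are the empty set, the $e$ singletons, the pairs $\{j-1,j+1\}$ and $\{j,j+1\}$ for $j\in\mathbb Z/e$, and the sets $\{1,\ldots,j\}$ for $3\leq j\leq e$. They are distinct because $e\geq5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
The assumption on $n$ gives $m\leq e+1$. We apply Proposition \ref{prop:criterion} with $k=e$. In each of the three cases below the variables $z_j$ are the $\zeta_i$ together with those of $y_0,\ldots,y_{m-1}$ which have no target.

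\emph{First case: $d_0\geq1$.} Choose distinct variables $f_0,\ldots,f_{m-1}$ among $v_3,\ldots,v_e$ and $w_3,\ldots,w_e$. This is possible since $2e-4\geq e+1\geq m$. Let $g=2e$ and put
$$\Phi_j=A_j,\qquad\Psi=B+\sum_{i=0}^{m-1}f_iy_i^2,\qquad\Psi'=B'.$$
These are admissible because $d_m\geq4$ and $d_i\geq1$ for all $i$. By Lemma \ref{lem:quartic} conditions $(a)$ and $(b)$ of Proposition \ref{prop:criterion} hold, with $c_0=\xi_e$, and the monomials which occur have distinct classes. The class of $c_0\xi_e$ is that of $c_1=1$. So we have a datum.

In the remaining cases $d_0=0$, so all $d_i$ are even, and $d_i\geq2$ for $i\geq1$. The coefficient of $y_0^2$ must now be constant, so we have to free the empty class. Let $\pi=(\xi_1\cdots\xi_e)^{-1}$, and let $\sigma$ be one of the variables $u_1,\ldots,u_g$ whose target is $\pi$. For $j\leq2e$ we have
\begin{equation}\label{eq:shift}
\sigma A_j-\pi\gamma_j(u_j-p_j)^2=\sigma\big(A_j-\gamma_j(u_j-p_j)^2\big)+\gamma_j(\sigma-\pi)(u_j-p_j)^2,
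\end{equation}
which lies in $I_{j-1}+(u_j-p_j)^2I_g$. So multiplying the $A_j$, $B$ and $B'$ by $\sigma$ has the effect of multiplying the corresponding monomials by $\pi$. This replaces their classes by the complements in $\{1,\ldots,e\}$. By Lemma \ref{lem:quartic}$(c)$ the new classes are distinct and have at least $e-2\geq3$ elements. The class of $c_0\xi_e=\pi\xi_e^2$ is still that of $c_1=\pi$.

\emph{Second case: $d_0=0$ and $d_m\geq6$.} Let $g=2e$ and $\sigma=w_e$, and put
$$\Phi_j=\sigma A_j,\qquad\Psi=\sigma B+y_0^2+\sum_{i=1}^{m-1}\xi_iy_i^2,\qquad\Psi'=\sigma B'.$$
These are admissible, since the products with $\sigma$ have degree at most five. As $m-1\leq e$, the additional monomials $1,\xi_1,\ldots,\xi_{m-1}$ have distinct classes with at most one element. So Proposition \ref{prop:criterion} applies.

\emph{Third case: $d_0=0$ and $d_m=4$.} The type $(0,2,\ldots,2,4)$ is excluded, so $m\geq2$ and $d_{m-1}=4$. Let $g=2e+1$, and let $\sigma=u_g=y_{m-1}$, with target $\pi$. Put
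\begin{gather*}
\Phi_j=\sigma A_j\quad(j\leq2e),\qquad\Phi_g=\xi_{m-1}(y_{m-1}-w_e)^2,\\
\Psi=\sigma B+y_0^2+\sum_{i=1}^{m-2}\xi_iy_i^2,\qquad\Psi'=\sigma B'.
\end{gather*}
These are admissible, because the coefficients of $y_{m-1}^2$, $y_{m-1}y_m$ and $y_m^2$ may all have degree four. For $j\leq2e$ condition $(a)$ follows from \eqref{eq:shift}. For $j=g$ it holds with $c_g=\xi_{m-1}$, since $w_e\equiv\pi$ modulo $I_{g-1}$. The monomials which occur are the same as in the second case, so Proposition \ref{prop:criterion} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
For the type $(d,\ldots,d)$ we have $N(D)=0$ when $D<d$, and $N(D)=m+1$ otherwise. So $(a)$ follows from Theorem \ref{thm:large} and $(c)$ follows from Proposition \ref{prop:rat}$(a)$. For $(b)$ it remains to consider the case $2^m\leq n$. Then $3m-3\leq2^m\leq n$, so Theorem \ref{thm:small} applies. The last inequality is trivial when $d>n$. When $d\leq n$ we have $W(n,d)\geq\binom nd$ and
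$$\binom nd\Big/\binom{n+d}d=\prod_{i=0}^{d-1}\Big(1-\frac d{n+d-i}\Big)\geq\Big(1-\frac d{n+1}\Big)^d\geq1-\frac{d^2}{n+1}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
If $d_1=0$ then $N(0)\geq2$, so the fibration is rational by Proposition \ref{prop:rat}$(a)$. If $d_m\leq2$ it is rational by Proposition \ref{prop:rat}$(b)$. Every other type which is not excluded satisfies the hypotheses of Theorem \ref{thm:small}, because $n\geq2^m\geq3m-3$.
\end{proof}

\end{document}
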